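# The Bogomolov property for polarized endomorphisms in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polarized endomorphism of a projective variety over a number field $K$. We prove that the canonical height of $f$ is bounded away from zero on the non-preperiodic points of bounded degree over $K^{\rm ab}$. We also determine exactly when the abelian points of small height are Zariski dense. The height gap holds over a larger class of fields, including $K^{\rm ab}(E_{\rm tors})$ for every elliptic curve $E/\mathbb Q$.

## 1. Introduction

Let $X$ be a projective variety over a number field $K$. Let $f:X\to X$ be *polarized*: $f^*L\cong L^{\otimes d}$ with $L$ ample and $d\ge2$. The canonical height $\hat h\ge 0$ satisfies $\hat h\circ f=d\hat h$ and vanishes exactly at the preperiodic points. We answer two questions. Does $\hat h$ have a gap above $0$ on $X(K^{\rm ab})$? For which $f$ are the abelian points of small height Zariski dense?

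### Previous results

The gap over $K^{\rm ab}$ is due to Amoroso–Dvornicich and Amoroso–Zannier for the Weil height [AD, AZ], to Baker–Silverman for abelian varieties [BS], and to Looper for certain polynomials [Lo]. The strongest results I know for general maps date from September 2026.

* Ferraguti and Pagano [FP] answer both questions for $X=\mathbb P^1$. Their proof uses the classification of periodic curves in $\mathbb P^1\times\mathbb P^1$.
* Ji, Song and Xie [JSX] work in any dimension. They determine when an entire dense backward orbit is virtually abelian. They also prove a rigidity theorem, for nef adelic line bundles, for generic small abelian sequences with *bounded ramification* at almost every place. This hypothesis fails already for primitive roots of unity of order $m!$.

Over non-abelian fields, Habegger [Hab] treated the Weil height and the Néron–Tate height of $E$ over $\mathbb Q(E_{\rm tors})$. For further results on the Weil height see [ADZ, AT, CT, Pi].

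### New results

For an algebraic extension $F/K$, put $X(F;r)=\{x\in X(\bar K):[F(x):F]\le r\}$. Write $G_K={\rm Gal}(\bar K/K)$.

**Definition 1.1.** Let $F/K$ be Galois. A finite place $v\mid p$ of $K$ is *central* if the following hold for a place $w\mid v$ of $\bar K$.

* **(C1)** Some $\varphi$ in the decomposition group of $w$ induces a positive power of Frobenius on the residue field and has central image in ${\rm Gal}(F/K)$.
* **(C2)** An open subgroup of the inertia group of $w$ in ${\rm Gal}(F/K)$ lies in a closed normal subgroup of ${\rm Gal}(F/K)$ that is a $p$-adic Lie group.

We call $F/K$ *admissible* if it has infinitely many central places.

There are two main families of examples.

1. Suppose $F$ is an ADZ field at $v$ in the sense of Piras [Pi]: the fixed field of the centre of ${\rm Gal}(F/K)$ has bounded local degree at $v$. Then an open subgroup of the decomposition group is central, so $v$ is central by local class field theory. In particular $K^{\rm ab}$ is admissible.
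2. Let $E/K$ be an elliptic curve and $F=K^{\rm ab}(E_{\rm tors})$. Every supersingular place $v$ is central. Indeed, a power of Frobenius is scalar on all $T_\ell E$ with $\ell\ne p$. On $T_pE$, inertia has open image in the image of the decomposition group [Se, IV, A.2.2], so a further power can be corrected by inertia to act trivially. The closed normal subgroup generated by inertia embeds in the product of ${\rm GL}_2(\mathbb Z_p)$ and a quotient of $\mathcal O_v^\times$. By Elkies [El], $F$ is therefore admissible if $E$ is defined over a subfield of $K$ with a real place.

**Definition 1.2** ([JSX]). Let $X$ be normal and geometrically integral. The map $f$ is *exceptional* if over $\bar K$ there exist

* a torsor $\alpha:P\to A$ under a torus $T$, over an abelian variety $A$;
* a morphism $\pi:P\to X$ that is finite onto a dense open subset;
* an integer $l\ge1$ and a morphism $\psi:P\to P$ covering a $d^l$-polarized isogeny $\psi_A$ of $A$, with $\psi(tz)=t^{d^l}\psi(z)$ and $\pi\psi=f^l\pi$.

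It is *exceptional with CM* if $A$ can be taken to have complex multiplication or to be a point.

**Theorem A.** *Let $F/K$ be admissible, $f$ a polarized endomorphism of any projective variety $X/K$, and $r\ge1$. There is $\varepsilon>0$ such that every $x\in X(F;r)$ is preperiodic or satisfies $\hat h(x)\ge\varepsilon$.*

In the next two theorems, $X$ is normal and geometrically integral of dimension $n\ge1$.

**Theorem B.** *If $F/K$ is admissible and $\{x\in X(F;r):\hat h(x)<\varepsilon\}$ is Zariski dense for every $\varepsilon>0$, then $f$ is exceptional.*

**Theorem C.** *The following are equivalent.*

1. *For some finite $K'/K$ and some $r$, the set $\{x\in X(K'^{\rm ab};r):\hat h(x)<\varepsilon\}$ is Zariski dense for every $\varepsilon>0$.*
2. *For some finite $K'/K$, the preperiodic points in $X(K'^{\rm ab})$ are Zariski dense.*
3. *The map $f$ is exceptional with CM.*

To my knowledge these theorems are new in dimension at least two, already for $F=K^{\rm ab}$ and $r=1$. For general admissible $F$ they are new also on $\mathbb P^1$. The constant $\varepsilon$ is not made effective.

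Heights tend to $0$ along a backward orbit. So if just a Zariski dense *subset* of the backward orbit of $x_0$ has bounded degree over $K^{\rm ab}$, then $f$ is exceptional with CM and $x_0$ is preperiodic. This strengthens the higher-dimensional Andrews–Petsche theorem of [JSX].

### Method

We start from the mechanism of [Pi], which builds on [AZ, ADZ, Hab, AT]. A central Frobenius element, or a deep ramification element with few conjugates, gives a congruence at a positive proportion of the places above $v$. Twisting by a central element then removes the interference of torsion. As in [CT], Sen's theorem supplies the ramification elements (§2).

Equidistribution turns the congruences into correspondences (§3); this idea appears in [FP] and [JSX]. The main new step is §4. It shows, without classifying the correspondences, that an infinite family of them forces $f$ to be étale in the orbifold sense along a fibration, which permits an induction on dimension. In §5 we classify orbifold-étale maps by the growth argument used for expanding maps [Gr]. A related classification for varieties of klt type is in [MYY]. The twisting argument appears in §§6–7.

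### Conventions

Places above a central place are central for $FK'/K'$ whenever $K'/K$ is finite. We may therefore enlarge $K$ freely.

A sequence is *small* if $\hat h\to0$ along it. It is *generic* if each proper closed subset contains only finitely many terms. Write $h$ for the Weil height. A morphism $u$ of quasi-projective varieties satisfies $h\circ u\le Ch+C$. If $u$ intertwines restrictions of two maps polarized with the same $d$, iteration gives
$$\hat h\circ u\le C\hat h. \tag{1.1}$$

For $S\subset X(\bar K)$, the Zariski closures of $\{x\in S:\hat h(x)<\varepsilon\}$ stabilize as $\varepsilon\to0$. We call the limit the *core* of $S$ (compare [FP, §2]). Every small sequence in $S$ eventually lies in the core. Every irreducible component of the core contains a generic small sequence from $S$, since $\bar K$ is countable. If $f(S)\subset S$, then $f$ maps the core into itself. In that case its components of maximal dimension are preperiodic, and one of them is periodic.

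## 2. Congruences between conjugates

Fix $r$, a central place $v\mid p$ with $p>\max(r,2)$, a place $w\mid v$ of $\bar K$, and a uniformizer $\varpi$ at $v$. Let ${\rm dist}$ be the chordal distance on $\mathbb P^N(\bar K)$ at $w$. For a power $q\ge1$ of the residue cardinality of $v$, let ${\rm Fr}_q$ raise coordinates to the power $q$.

For $0<\delta\le1$, let $\mathcal C(q,\delta)$ be the set of pairs $(x,y)$ such that
$${\rm dist}(\sigma y,{\rm Fr}_q(\sigma x))\le|\varpi|^\delta \tag{2.1}$$
for a set of $\sigma\in G_K$ of Haar measure at least $\delta$. This set of pairs is $G_K$-stable.

**Lemma 2.1.** *In a profinite group, let $H$ be a closed normal subgroup of order prime to $p$, and let $S$ be a pro-$p$ subgroup. If $\sigma$ centralizes $S$ modulo $H$, then some element of $H\sigma$ centralizes $S$.*

*Proof.* Both $S$ and $\sigma S\sigma^{-1}$ are Sylow subgroups of $HS$. So some element of $H\sigma$ normalizes $S$. It centralizes $S$ because $S\cap H=1$. ∎

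**Proposition 2.2.** *Let $(x_m)$ be a sequence in $\mathbb P^N(F;r)$, and let $M_m$ be the Galois closure of $K(x_m)/K$. After passing to a subsequence, one of the following holds.*

* **(U)** *There are $q>1$ and $\delta$ such that, for all $j\ge1$ and all $m$, some conjugate $y$ of $x_m$ satisfies $(x_m,y)\in\mathcal C(q^j,\delta)$.*
* **(R)** *For each $k\ge1$ there is $\delta$ with the following property. For large $m$, every Sylow $p$-subgroup of ${\rm Gal}(M_m/K)$ contains an element $\tau$ such that the points $\tau^ax_m$, $0\le a<p^k$, are distinct and every pair of them lies in $\mathcal C(1,\delta)$.*

*Proof.* We drop the index $m$. Let $M_0$ be the Galois closure of $K(x)\cap F$, and put $H={\rm Gal}(M/M_0)$. We have $[K(x):K(x)\cap F]\le r$. Thus $H$ acts faithfully on the conjugates of $x$ with orbits of size at most $r$, and its exponent divides $r!$. In particular $M/M_0$ is tame above $v$, and the ramification indices over $v$ satisfy $e(M)\le r!\,e(M_0)$. We may assume that $e(M_0)$ is bounded or tends to infinity.

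*Bounded ramification.* Let $\varphi$ be as in (C1), inducing $a\mapsto a^q$. For all $\sigma\in G_K$,
$${\rm dist}(\varphi^j\sigma x,{\rm Fr}_{q^j}(\sigma x))\le|\varpi|^{1/e(M)}.$$
By centrality, $\sigma^{-1}\varphi^j\sigma x$ is an $F$-conjugate of $\varphi^jx$. It therefore takes some value $y$ on a set of measure at least $1/r$. This gives (U).

*Unbounded ramification.* Fix $k$. For large $m$ we construct $\tau\in{\rm Gal}(M/K)$ with the following properties, where $C_1,C_2$ do not depend on $m$.

1. Both $\tau$ and $\tau|_{M_0}$ have order $p^k$.
2. $|\tau a-a|_w\le|\varpi|^{1/C_1}$ for all $w$-integral $a\in M$.
3. $\tau|_{M_0}$ lies in a normal $p$-subgroup of ${\rm Gal}(M_0/K)$ and has at most $C_2$ conjugates.

The Lie group in (C2) has a characteristic open uniform subgroup $N_0$ [DDMS, Chapters 4 and 8]. Let $I\subset{\rm Gal}(F/K)$ be the inertia group. Choose an open normal uniform subgroup $J$ of $I$ contained in $N_0$, and put $J_i=J^{p^i}$. Sen's theorem [Sen] gives a constant $c$ such that, in the upper numbering,
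$$I^{ie+c}\subset J_i\subset I^{ie-c},\qquad e=e(v/p).$$

Let $p^s$ be the exponent of the image of $J$ in ${\rm Gal}(M_0/K)$. Then $s\to\infty$. The image of $J_{s-k}$ contains an element of order $p^k$. This element lies in $I_{M_0}^u$, where $u=(s-k)e-c$. The group $I^{u-1}_{M_0}$ lies in the image of $J_{s-k-c'}$ for a constant $c'$. Hence its order is at most $C_1=p^{(k+c')\dim J}$.

For $t>0$, the $p$-group $I_M^t$ maps isomorphically onto $I_{M_0}^t$. Lift our element to $\tau\in I_M^u$. The lower index corresponding to $u$ is
$$\int_0^u[I_M:I_M^t]\,dt\ \ge\ e(M)/C_1 .$$
This proves 1 and 2.

The image $\bar N$ of $N_0$ in ${\rm Gal}(M_0/K)$ is a normal powerful $p$-group. Such a group has exactly $[\bar N:\bar N^{p^k}]$ elements of order at most $p^k$ (Héthelyi–Lévai; see [FA]). This proves 3, with $C_2=p^{k\dim N_0}$.

Now let $x'$ be any conjugate of $x$. Let $H_0\subset H$ be the subgroup fixing all the points $\tau^ax'$; its index is at most $r^{p^k}$. Let $C(\tau)$ be the centralizer of $\tau$. By Lemma 2.1 and property 3, $C(\tau)H$ has index at most $C_2$. So $C(\tau)H_0$ has measure at least $(C_2r^{p^k})^{-1}$. For $\sigma$ in this set, $\sigma\tau^ax'=\tau^a\sigma x'$. By property 2, all pairs $(\tau^ax',\tau^bx')$ lie in $\mathcal C(1,\delta)$, with $\delta$ independent of $m$.

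By Galois stability, the same holds for $x$ and any conjugate of $\tau$. Choose a conjugate whose $p^{k-1}$-th power is not the identity on $K(x)\cap F$. Then the points $\tau^ax$ are distinct, and they remain distinct if we conjugate $\tau$ further by $H$. Finally let $S$ be a Sylow $p$-subgroup. Property 3 gives $\tau\in HS$, so some $H$-conjugate of $\tau$ lies in $S$. ∎

## 3. Small points produce symmetries

In §§3–5, $X$ is normal and geometrically integral of dimension $n\ge1$.

By [Fak, Corollary 2.2], after replacing $L$ by a power, we may embed $X$ in $\mathbb P^N$ so that $f$ extends to an endomorphism of $\mathbb P^N$. Call $v\mid p$ *good* if $p\nmid d$, the extension has good reduction, and the reduction $X_v$ of $X$ is geometrically integral. Almost all places are good.

Fix a good $v$. The map $f$ does not increase ${\rm dist}$ and commutes with ${\rm Fr}_q$ modulo $\varpi$. Hence $\mathcal C(q,\delta)$ is stable under $f\times f$. Let $W(q,\delta)$ be the core of $\mathcal C(q,\delta)\cap(X\times X)$. Write $\pi_1,\pi_2$ for the projections, and $L_i=\pi_i^*L$.

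**Lemma 3.1.** *We have $\dim W(q,\delta)\le n$. Every $n$-dimensional component $\Gamma$ has the following properties.*

* (a) *At some place $w'\mid v$ of $\bar K$, the reduction of $\Gamma$ contains the graph of ${\rm Fr}_q$ on $X_v$.*
* (b) *$L_2\equiv qL_1$ numerically on $\Gamma$. In particular, both projections are finite and surjective.*
* (c) *If $q=1$ and $\Gamma$ is not the diagonal, then no $(f\times f)^j\Gamma$ is the diagonal.*
* (d) *If $(f\times f)^k\Gamma=\Gamma$, then $1\times f^k$ and $f^k\times1$ map $\Gamma$ birationally onto its images.*

*Proof.* Let $\Gamma$ be any component, defined over a number field $K'$. Take a generic small sequence in $\Gamma\cap\mathcal C(q,\delta)$. Decompose $G_K$ into cosets of $G_{K'}$ and pass to a subsequence. We obtain $w'\mid v$ at which a proportion at least $\delta$ of the $K'$-conjugates of each term satisfies (2.1).

Put $M=aL_1+bL_2$ with integers $a,b>0$. By Zhang's inequality [Zh1], $\Gamma$ has canonical height zero for $M$. By Yuan's theorem [Yu], the Galois orbits equidistribute on the Berkovich space of $\Gamma$ at $w'$. The canonical metric at $w'$ is the standard model metric. So the limit measure is a finite sum of atoms, which reduce to the generic points of the components $Y$ of the reduction of $\Gamma$ [CL]. The mass above $Y$ is
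$$m_Y\deg_M(Y)/\deg_M(\Gamma),$$
where $m_Y$ is the multiplicity of $Y$.

Condition (2.1) defines a closed subset of the Berkovich space, so this subset contains an atom. Hence some $Y$ lies in the graph of ${\rm Fr}_q$. This gives $\dim\Gamma\le n$ and (a).

(b) Now $Y$ is the graph, and $\deg_M Y=(a+qb)^n\deg X$. The limit measure does not depend on $a,b$. Hence $(aL_1+bL_2)^n\cdot\Gamma=c(a+qb)^n$ for a constant $c$. Put $H=L_1+L_2$ and $D=L_2-qL_1$. On $\Gamma$ we get $D\cdot H^{n-1}=0$, and also $D^2\cdot H^{n-2}=0$ if $n\ge2$. The Hodge index theorem [MZ, Lemma 2.3] gives $D\equiv0$. So each $L_i$ is ample on $\Gamma$.

(c) Let $\Omega$ be an algebraic closure of $\bar K(\Gamma)$, and let $(x,y)\in\Gamma(\Omega)$ be the generic point. The atom found above is an absolute value $\xi$ on $\bar K(\Gamma)$; extend it to $\Omega$. The reduction $\bar x$ is generic in $X_v$, and $\bar y={\rm Fr}_q\bar x$.

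The reduction of $f^j$ has degree prime to $p$, so it is unramified at the generic point of $X_v$. Consequently:

(∗) Two points of $X(\Omega)$ with the same generic reduction and the same image under $f^j$ are equal.

Applied to $x$ and $y$, this proves (c).

(d) Put $g=(f\times f)^k|_\Gamma$. Let $\Xi$ be the set of absolute values on $\bar K(\Gamma)$ that extend $w'$ and for which $x$ has generic reduction. They all have the same restriction to $\bar K(x)$, because $X_v$ is geometrically integral. So $\Xi$ is finite. A point of $X$ has generic reduction if and only if its image under $f$ does. As absolute values extend to finite extensions, $g$ maps $\Xi$ onto itself, hence bijectively.

Suppose $(x',y')\in\Gamma(\Omega)$ and $g(x',y')=g(x,y)$. Then $(x',y')$ is generic in $\Gamma$ and defines $\xi'\in\Xi$ with $g\xi'=g\xi$. Hence $\xi'=\xi$, and so $\bar y'={\rm Fr}_q\bar x'$. If $x'=x$, then $\bar y'=\bar y$, and (∗) gives $y'=y$. If $y'=y$, then $\bar x'=\bar x$, and (∗) gives $x'=x$. ∎

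A *symmetry* of $f$ is an irreducible $(f\times f)$-periodic subvariety of $(X\times X)_{\bar K}$ that has finite surjective projections and satisfies (d).

**Proposition 3.2.** *If $F/K$ is admissible and $X(F;r)$ contains a generic small sequence $(x_m)$, then $f$ has an infinite set $\mathcal G$ of symmetries that is stable under $f\times f$.*

*Proof.* Choose a good central place with $p>\max(r,2)$. Let $\mathcal G$ consist of the periodic $n$-dimensional components of all the sets $W(q,\delta)$. Apply Proposition 2.2.

In case (U), each $W(q^j,\delta)$ dominates $X$, so it contains a member of $\mathcal G$. These members are distinct for distinct $j$, by (b).

In case (R), fix $k$. Choose $j$ so that $(f\times f)^j$ sends every $n$-dimensional component of $W(1,\delta)$ to a periodic one. By genericity, for large $m$ each pair $(\tau^ax_m,\tau^bx_m)$ lies on an $n$-dimensional component. By (c) and genericity, the $p^k$ points $f^j(\tau^ax_m)$ are distinct for large $m$. So the members of $\mathcal G$ together have at least $p^k$ points above $f^j(x_m)$. The sum of their degrees over $X$ is therefore at least $p^k$, for every $k$. ∎

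## 4. Symmetries remove ramification

The geometry in this section is over $\bar K$. For a Weil divisor $D$, put $\deg D=D\cdot L^{n-1}$, so that $\deg f^*D=d\deg D$. The ramification formula gives
$$\deg K_X\le0. \tag{4.1}$$

Write $e_f(D)$ for the ramification index along a prime divisor $D$. Let $\Sigma$ be the set of prime divisors with finite backward orbit. Such a divisor satisfies $f^{k*}D=d^kD$ for some $k$, so its cycle contains a ramified divisor. Thus $\Sigma$ is finite and totally invariant. Let $\mathcal D$ be the set of all other prime divisors.

Call $f$ *orbifold-étale* if there is a function $\nu:\mathcal D\to\mathbb Q_{>0}$, equal to $1$ at almost all $D$, with
$$\nu(fD)=e_f(D)\,\nu(D)\qquad(D\in\mathcal D). \tag{4.2}$$

### A candidate for $\nu$

A *cover* of $X$ is a finite surjection from an irreducible normal variety. Fibre products of covers are always normalized. A cover is *periodic* if it is isomorphic to its pullback by some $f^k$. The isomorphism then gives a polarized lift $g$ of $f^k$. (For the related orbifolds in dimension one, see [Pa].)

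If a disjoint union of covers is isomorphic to its pullback, then pullback permutes the isomorphism classes of its components. This has three consequences.

* Components of fibre products of periodic covers are periodic. So are Galois closures.
* Pullback by $f$ permutes the periodic Galois covers.
* If $X'\to X$ is periodic with lift $g$, then a cover $X''\to X'$ is $g$-periodic if and only if $X''\to X$ is $f$-periodic. For "if", view $X''$ as a component of $X''\times_XX'$. For "only if", compose the pullback squares.

Let $\nu_X(D)\in\mathbb N\cup\{\infty\}$ be the supremum of the ramification indices above $D$ in periodic covers. For a periodic cover $\pi:X'\to X$ we obtain
$$\nu_X(\pi D')=e_\pi(D')\,\nu_{X'}(D'). \tag{4.3}$$

If $\pi$ is periodic and Galois, then $K_{X'}=\pi^*(K_X+\Delta)$, where each branch divisor has coefficient at least $1/2$ in $\Delta$. By (4.1) for $X'$, the branch locus has degree at most $-2\deg K_X$. Any finitely many periodic covers are dominated by a periodic Galois cover. Hence $\nu_X(D)=1$ for almost all $D$.

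A Galois cover with index $m$ above $fD$ pulls back to one with index $m/\gcd(m,e_f(D))$ above $D$. So the finite set $\{\nu_X=\infty\}$ is totally invariant. Thus $\nu_X$ is finite on $\mathcal D$.

### The invariant fibration

Let $\mathcal G$ be an infinite $(f\times f)$-stable set of symmetries. Put $\mathcal K=\bar K(X)$ and
$$\mathcal K_0=\{a\in\mathcal K:\ \pi_1^*a=\pi_2^*a\text{ on every }\Gamma\in\mathcal G\}.$$
This field is $f^*$-stable. Its transcendence degree is less than $n$, since the members of $\mathcal G$ give infinitely many primes of $\mathcal K\otimes_{\mathcal K_0}\mathcal K$.

Call $D$ *horizontal* if ${\rm ord}_D$ vanishes on $\mathcal K_0^\times$, and *vertical* otherwise. Since $\mathcal K_0$ is algebraic over $f^*\mathcal K_0$, the divisor $D$ is horizontal if and only if $fD$ is.

**Lemma 4.1.** *The function $\nu_X$ satisfies (4.2) at every horizontal $D\in\mathcal D$.*

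*Proof.* For $D\in\mathcal D$, put $\epsilon(D)=e_f(D)\nu_X(D)/\nu_X(fD)$. This equals $1$ for almost all $D$. Define the $\mathbb Q$-divisor
$$B=\sum_{\epsilon(D)\ne1}\frac{D}{\nu_X(D)}.$$
We must show that its horizontal part $B_{\rm hor}$ is zero.

Take $\Gamma\in\mathcal G$ and $\Gamma'=(f\times f)\Gamma$. Replace both by their normalizations, and let $u:\Gamma\to\Gamma'$ be the induced map. By (d) and a comparison of degrees, both projections of $\Gamma$ are periodic covers, with the *same* lift $(f\times f)^k$. So (4.3) applies to both projections, with the same function $\nu_\Gamma$. The same is true of $\Gamma'$.

Let $D'$ be a prime divisor of $\Gamma$. For either $i$, we have $\pi_iD'\in\mathcal D$ if and only if $D'$ has infinite backward orbit. In that case, (4.3) and the multiplicativity of ramification indices give
$$\epsilon(\pi_iD')=\frac{e_u(D')\,\nu_\Gamma(D')}{\nu_{\Gamma'}(uD')},\qquad \frac{e_{\pi_i}(D')}{\nu_X(\pi_iD')}=\frac1{\nu_\Gamma(D')}.$$
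The right-hand sides do not depend on $i$. Hence $\pi_1^*B=\pi_2^*B$ on every $\Gamma\in\mathcal G$. As $\mathcal G$ is stable, the same holds for every $f^{j*}B$.

All the divisors $f^{j*}B$ are defined over one number field. Over that field the class group of $X$ is finitely generated, by the Mordell–Weil and Néron–Severi theorems on a resolution. So there are $0\ne Q\in\mathbb Z[t]$ and $\phi\in\mathcal K^\times$ with $Q(f^*)B={\rm div}\,\phi$.

We now use logarithmic derivatives, as in the Darboux–Jouanolou theorem. Put $\phi_j=\phi\circ f^j$ and $\eta_j=d\phi_j/\phi_j$. On each $\Gamma$, the functions $\pi_1^*\phi_j$ and $\pi_2^*\phi_j$ have the same divisor. Hence $\pi_1^*\eta_j=\pi_2^*\eta_j$.

Take the least $j$ for which there is a relation $\eta_j=\sum_{i<j}a_i\eta_i$ with $a_i\in\mathcal K$. The forms $\eta_i$ with $i<j$ remain independent on $\Gamma$. Comparing the two pullbacks therefore gives $a_i\in\mathcal K_0$.

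If $D$ is horizontal, then $\mathcal K_0$ lies in the local ring of $D$ and injects into its residue field. Taking residues gives ${\rm ord}_D\phi_j=\sum a_i\,{\rm ord}_D\phi_i$ in $\mathcal K_0$. So the nonzero polynomial $(t^j-\sum a_it^i)Q(t)$, evaluated at $f^*$, kills $B_{\rm hor}$ in ${\rm Div}(X)\otimes\mathcal K_0$.

Thus the divisors $f^{i*}B_{\rm hor}$ span a finite-dimensional space, and involve only finitely many prime divisors. Every component of $B_{\rm hor}$ then lies in $\Sigma$. Hence $B_{\rm hor}=0$. ∎

Let $\mathcal K_1$ be the algebraic closure of $\mathcal K_0$ in $\mathcal K$. The next construction is Nakayama's Chow reduction [Na].

**Lemma 4.2.** *The field $\mathcal K_1$ has a normal projective model $Y$ on which $f$ induces a $d$-polarized endomorphism $g$. The graph of $\rho:X\dashrightarrow Y$ is equidimensional over $Y$, and $\hat h_g\circ\rho\le C\hat h_f$ on the domain of $\rho$.*

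*Proof.* Let $Y$ be the normalized closure, in the Chow variety of $X$, of the family of general fibres. Let $Z_y$ be the cycle attached to $y$. The support of this equidimensional family is the graph of $\rho$.

There is a constant $c$ with $f_*Z_y=cZ_{g(y)}$ for general $y$. So the graph of the rational map $g$ lies in the closed set $\{(y,y'):f_*Z_y=cZ_{y'}\}$. This set has finite fibres over $y$, so $g$ is a morphism by Zariski's main theorem. A surjective endomorphism dominated, through an equivariant rational map, by a $d$-polarized one is $d$-polarized [MZ, Theorem 1.3].

Since $f$ is finite and $X$ is normal, a rational function $a$ is regular at $f(x)$ whenever $f^*a$ is regular at $x$. As $\rho f=g\rho$, the domain of $\rho$ is $f$-stable. Now apply (1.1). ∎

**Proposition 4.3.** *If $F/K$ is admissible and $X(F;r)$ contains a generic small sequence, then $f$ is orbifold-étale.*

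*Proof.* We use induction on $n$. Take $\mathcal G$ from Proposition 3.2 and $Y$ as above, so that $\dim Y<n$. If $Y$ is a point, every divisor is horizontal and Lemma 4.1 applies.

Otherwise, enlarge $K$ so that $Y,g,\rho$ are defined over $K$. The image of our sequence is generic and small in $Y(F;r)$. By induction $g$ is orbifold-étale, with some function $\mu$.

Let $D\in\mathcal D$ be vertical. By equidimensionality, ${\rm ord}_D$ restricts on $\mathcal K_1$ to $e_\rho(D)\,{\rm ord}_{\rho D}$ for a prime divisor $\rho D$ of $Y$. Only finitely many $D$ lie over each divisor of $Y$, so $\rho D$ has infinite backward orbit. Moreover $e_\rho(D)=1$ for almost all $D$, because the general fibre is reduced.

Put $\nu(D)=\mu(\rho D)/e_\rho(D)$ for vertical $D$, and $\nu(D)=\nu_X(D)$ for horizontal $D$. For vertical $D$, equation (4.2) follows from
$$e_f(D)\,e_\rho(fD)=e_\rho(D)\,e_g(\rho D).$$
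For horizontal $D$ it is Lemma 4.1. ∎

## 5. Orbifold-étale maps are exceptional

Theorem B follows from Proposition 4.3 and the next result.

**Theorem 5.1.** *An orbifold-étale polarized endomorphism is exceptional.*

Fix an embedding $\bar K\subset\mathbb C$. Each $D\in\mathcal D$ has a preimage $D'$ under some $f^k$ with $\nu(D')=1$. So $\nu(D)=e_{f^k}(D')$ is an integer.

Let $V$ be the smooth locus of $X$, minus the divisors in $\Sigma$ and those with $\nu>1$. Write $\gamma_D$ for a meridian of $D$, and put
$$\Pi=\pi_1(V)/\langle\!\langle\gamma_D^{\nu(D)}:D\in\mathcal D\rangle\!\rangle .$$
Any smaller dense Zariski open set gives the same group. By (4.2), $f$ induces an endomorphism $\theta$ of $\Pi$, defined up to conjugacy. Also by (4.2), the monodromy of each $f^k$ factors through $\Pi$. For suitable $k$, the monodromy of $\gamma_D$ has a cycle of length $\nu(D)$. So $\gamma_D$ has order exactly $\nu(D)$ in $\Pi$.

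### Step 1. The group $\Pi$ is virtually nilpotent

Let $\omega$ be the Fubini–Study form. Choose a nonzero section $s$ of a power of $L$ that vanishes on $X\setminus V$, and put $u=\log\|s\|$. For $z$ outside a proper algebraic subset $B_k$, the map $f^k$ is étale over $z$ and $f^{-k}(z)\subset V$. For such $z$ set
$$a_k(z)=d^{-nk}\sum_{f^ky=z}\|(D_yf^k)^{-1}\|,\qquad u_k(z)=d^{-nk}\sum_{f^ky=z}|u(y)|.$$
With constants independent of $k$, we have
$$\int a_k^2\,\omega^n\le Cd^{-nk}\int\omega\wedge(f^{k*}\omega)^{n-1}\le C'd^{-k},$$
$$\int u_k\,\omega^n=\int|u|\,(d^{-k}f^{k*}\omega)^n\le C'.$$
The last bound is the Chern–Levine–Nirenberg inequality on a resolution. It applies because $d^{-k}f^{k*}\omega=\omega+dd^cg_k$ with $g_k$ uniformly bounded.

Choose finitely many smooth loops $\gamma_i$, based at $z_0$, that generate $\pi_1(V)$. Flows of finitely many compactly supported vector fields give a family $(\Phi_b)$ of diffeomorphisms of $V$, indexed by a small ball, such that $b\mapsto\Phi_b(z)$ is a submersion for every $z$ on the loops. Apply Fubini's theorem and Markov's inequality in $b$. For each $k$, we can move the loops by some $\Phi_b$ so that they avoid $B_k$ and
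$$\int_{\gamma_i}a_k\le Cd^{-k/2},\qquad u_k(z_0)\le C .$$

At least $3/4$ of the fibre $f^{-k}(z_0)$ lies in the compact set $Q=\{|u|\le4C\}\subset V$. Choose $\eta>0$ so that every loop of length at most $2\eta$ based in $Q$ is contractible in $V$.

Put $R=\eta d^{k/2}/(4C)$. Represent each element of the ball of radius $R$ in $\Pi$ by one word of length at most $R$. Each letter permutes the fibre, so the lifts of such a word under $f^k$ have average length at most $\eta/4$. Hence at least half of its lifts start in $Q$ and have length at most $\eta$.

It follows that some $y\in Q$ is the starting point of such a short lift for at least half of the words. Two of these lifts with the same endpoint form a contractible loop. Applying $\theta^k$, we see that the two words are equal in $\Pi$. So the ball has at most $2d^{nk}$ elements.

Thus $\Pi$ has polynomial growth. By Gromov's theorem [Gr], it is virtually nilpotent.

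### Step 2. Reduction to an étale map

Let $m$ be the index of a torsion-free nilpotent normal subgroup of finite index in $\Pi$. The subgroup $\Pi'$ generated by all $m$-th powers is torsion-free, nilpotent, normal, $\theta$-stable and of finite index. Let $\pi:X'\to X$ be the corresponding Galois cover. Then $f$ lifts to a polarized endomorphism $f'$ of $X'$. Both $X'$ and $f'$ are defined over $\bar K$.

The ramification index of $\pi$ above $D\in\mathcal D$ is $\nu(D)$. So $f'$ is unramified in codimension one on the totally invariant open set $U=X'\setminus\pi^{-1}(\bigcup\Sigma)$. Let $P$ be the smooth locus of $U$. Then $\pi_1(P)=\Pi'$. Since $P$ is stable under the Galois group, it is finite over an open subset of $X$.

By purity, $f'$ is étale over $P$, and so $f'^{-1}(P)\subset P$.

Conversely, let $x\in P$. Take a small connected analytic neighbourhood $O$ of $f'(x)$. Let $O'$ be the component of $f'^{-1}(O)$ containing $x$; it lies in a ball in $P$. Removing an analytic set of codimension at least two leaves this ball simply connected. So a finite-index subgroup of $\pi_1(O_{\rm reg})$ dies in $\Pi'$. As $\Pi'$ is torsion-free, all of $\pi_1(O_{\rm reg})$ dies. The covering $f'$ is therefore trivial over $O_{\rm reg}$. By normality $O'\to O$ is an isomorphism, and $f'(x)\in P$.

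We now rename $(X',f',\Pi')$ as $(X,f,\Pi)$. So $f:P\to P$ is finite étale of degree $d^n$. It induces an injective endomorphism $\theta$ of $\Pi$ whose image has index $d^n$. We note:

(†) No nonempty proper closed subset $Z\subset P$ satisfies $f^{-1}Z\subset Z$.

Indeed, taking the preimage multiplies the degree of the top-dimensional part of $Z$ by $d^{\,n-\dim Z}>1$.

### Step 3. Eigenvalues

Let $\alpha:P\to A$ be the Albanese map of a smooth compactification. It is dominant, and $f$ induces a $d$-polarized map $f_A$ [MZ, Theorem 1.3 and Corollary 1.4]. The eigenvalues of $f_A$ on $H_1(A)$ have modulus $\sqrt d$. Take a fixed point of $f_A$ as the origin.

Let $A'$ be the normalization of $A$ in the algebraic closure of $\bar K(A)$ in $\bar K(X)$. It also carries a polarized endomorphism. Its canonical divisor is the ramification divisor over $A$, which vanishes by (4.1). So $A'$ is an abelian variety, and hence $A'=A$. Thus the general fibre of $\alpha$ is irreducible.

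Residues embed $H^1(P,\mathbb Q)/H^1(A,\mathbb Q)$ equivariantly in the space of divisors of $X$ supported in $X\setminus P$. For injectivity, note that on a log resolution a residue divisor is numerically trivial, so it vanishes if it is exceptional. An iterate $f^k$ acts on this space of divisors as $d^k$. So the remaining eigenvalues on $H_1(P)$ have modulus $d$.

Let $\mathfrak n$ be the rational Malcev Lie algebra of $\Pi$. Then $\theta$ acts on $\mathfrak n$ with $|\det\theta|=d^n$. All its eigenvalues have modulus greater than $1$, because $\mathfrak n/[\mathfrak n,\mathfrak n]=H_1(P,\mathbb Q)$.

### Step 4. The centre comes from an algebraic group

Lift $f$ to an automorphism $\Lambda$ of the universal cover $\tilde P$, with $\Lambda\gamma\Lambda^{-1}=\theta(\gamma)$. The centre $Z$ of $\Pi$ is a $\theta$-stable lattice in the centre $\mathfrak z$ of $\mathfrak n$.

The groups $Z_k=\Lambda^{-k}Z\Lambda^k\cong\theta^{-k}Z$ increase with $k$ and commute with $\Pi$. They act on $P$ by deck transformations of $f^k$. These extend to automorphisms of $X$ over $\bar K$ that fix the numerical class of $L$.

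The automorphisms fixing that class form an algebraic group. Let $G^+$ be the Zariski closure in it of the image of $\bigcup Z_k$. This group is commutative and preserves $P$. Let $G$ be its identity component, of index $m$, and let $T$ be the maximal torus of $G$.

The closed subgroup $\{(g,g'):f\circ g=g'\circ f\}$ of $G^+\times G^+$ projects bijectively onto the first factor. So it is the graph of an endomorphism $\theta_G$, which preserves $T$.

Let $\mathfrak v\subset\mathfrak z$ be the image of $H_1(G,\mathbb Q)$ under an orbit map. It is $\theta$-stable. We claim that $\mathfrak v=\mathfrak z$.

For $z\in Z_k$, the element $z^m$ acts on $P$ as a torsion element $g\in G$. Lift $g$ to an element $\tilde g$ of the universal cover of $G$, which acts on $\tilde P$ and commutes with $\Pi$. Then $z^m=\tilde g\gamma$ with $\gamma\in\Pi$, and necessarily $\gamma\in Z$. A power of $\tilde g$ lies in $\pi_1(G)$. In additive notation, this gives
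$$m\,\theta^{-k}Z\subset Z+\mathfrak v\qquad\text{for all }k .$$
Since $\theta^{-1}$ is contracting on $\mathfrak z/\mathfrak v$, this quotient is zero.

### Step 5. The dimension of $T$

By Morgan and Hain [Mo, Hai], $\mathfrak n$ carries a mixed Hodge structure. It is compatible with the bracket, functorial for pointed morphisms, and induces the usual structure on $H_1(P)$. Thus $\mathfrak n=W_{-1}\mathfrak n$ and $\mathfrak n/W_{-2}\mathfrak n=H_1(A,\mathbb Q)$.

The lowest nonzero step of the weight filtration is central, so it lies in the image of $H_1(G)$. We have $W_{-3}H_1(G)=0$ and $W_{-2}H_1(G)=H_1(T)$. By strictness, $W_{-3}\mathfrak n=0$. Hence $W_{-2}\mathfrak n$ is central and is the image of $H_1(T)$.

Now $W_{-2}\mathfrak n$ is an extension of $W_{-2}H_1(P)$ by a quotient of $\bigwedge^2H_1(A)$. By Step 3, all eigenvalues of $\theta$ on it have modulus $d$. Comparing determinants gives
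$$n=\dim A+\dim W_{-2}\mathfrak n\le\dim A+\dim T.$$
A faithful torus action is generically free, and $T$ preserves the fibres of $\alpha$. Therefore $\dim T=n-\dim A$. As $f$ is finite, $\theta_G|_T$ is an isogeny.

### Step 6. The torsor

The critical locus of $\alpha$ and the locus of infinite $T$-stabilizers are empty, by (†). Call $a\in A$ *regular* if the fibre $P_a$ is a single free $T$-orbit. A general $a$ is regular.

The variety $P\times_{A,f_A}A$ is connected, since $\pi_1(P)\to\pi_1(A)$ is onto, and $P$ is finite étale over it. So every map $P_a\to P_{f_A(a)}$ is surjective and étale, of the same degree. A general $a$ shows that this degree is $\deg\theta_G|_T$.

If $a$ is regular, then $P_{f_A(a)}=T/S$ for a finite group $S$, and comparing degrees gives $S=1$. So $f_A(a)$ is regular. Backward orbits of $f_A$ are dense, so every point of $A$ is regular. Thus $\alpha$ is a $T$-torsor.

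Finally, the normalized closure of $P_0$ in $X$ is a projective toric variety. The polarized map induced by $f$ permutes its boundary divisors. So some $f^l$ pulls back each of them to $d^l$ times itself. Hence $\theta_G^l$ multiplies each ray generator by $d^l$, which gives $\theta_G^l|_T=[d^l]$. This proves Theorem 5.1, and with it Theorem B. ∎

## 6. Tori and abelian varieties

Let $G$ be $\mathbb G_m$ or a geometrically simple abelian variety of dimension $n$, written additively. We apply §3 to $f=[2]$, on $X=\mathbb P^1$ or on $X=G$ with $L$ symmetric. We add good reduction of $G$, compatible with $X_v$, to the definition of a good place.

By the Bogomolov conjecture, proved by Zhang [Zh1, Zh2], a subvariety of a torus or abelian variety that contains a generic small sequence is a torsion coset. In particular, every small sequence of non-torsion points of $G$ is generic.

**Lemma 6.1.** *Let $\Gamma$ be an $n$-dimensional component of $W(q,\delta)$. Then $\hat h(y)=q\hat h(x)$ on $\Gamma$, and some element of ${\rm End}(G_{\bar K})\otimes\mathbb Q$ reduces to ${\rm Fr}_q$ at a place above $v$. If $q=1$, then $\Gamma$ is the graph of translation by a point of $p$-power order.*

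*Proof.* The variety $\Gamma$ is a torsion coset that is finite over the first factor. So it is a torsion translate of $\{(ma,\beta a):a\in G\}$ for some $m\ge1$ and some endomorphism $\beta$. Lemma 3.1(b) gives the height relation. By Lemma 3.1(a), $\beta$ reduces to $m{\rm Fr}_q$. If $q=1$, then $\beta=m$, so $\Gamma$ is the graph of translation by a torsion point. This point reduces to $0$, so it has $p$-power order. ∎

**Proposition 6.2.** *Let $F/K$ be admissible and let $G$ be a torus or an abelian variety. The non-torsion points of $G(F;r)$ have height bounded away from $0$.*

*Proof.* After enlarging $K$ and applying an isogeny, we may assume $G$ is as above. Suppose $(x_m)$ is a small sequence of non-torsion points of $G(F;r)$.

Choose a good central place $v\mid p$ with $p>\max(2,r^{2n+1})$. Enlarge $K$ so that $G[p]$ is rational. Choose a second good central place, not above $p$, and let $\varphi'$ be as in (C1) for it.

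Let $\chi\in\mathbb Z[t]$ be the characteristic polynomial of $\varphi'$ on $T_pG$. It has degree at most $2n$, and its roots have modulus greater than $1$. Galois orbits are finite, so $\chi(\sigma)$ is injective on $G(\bar K)\otimes\mathbb Q$ for every $\sigma\in G_K$.

Let $F_1$ be the compositum of all extensions of $F$ of degree at most $r$. Then $H={\rm Gal}(F_1/F)$ has order prime to $p$. Let $S$ be a Sylow pro-$p$ subgroup of ${\rm Gal}(F_1/K)$. By Lemma 2.1, some $\sigma\in H\varphi'$ centralizes $S$. The extension $K(G[p^\infty])/K$ is pro-$p$. So the $p$-power torsion of $G(F_1)$ lies in $G(F)$, and it is killed by $\chi(\sigma)$.

Put $y_m=\chi(\sigma)x_m$. This is a small sequence of non-torsion points of $G(F;r^{2n+1})$, so it is generic. Apply Proposition 2.2 to it. For large $m$, the resulting pairs lie on $n$-dimensional components of the corresponding set $W$.

In case (U), Lemma 6.1 says that a conjugate of $y_m$ has height $q\hat h(y_m)$. This is impossible, as $q>1$ and $\hat h(y_m)>0$.

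In case (R), we obtain $\tau\in S$ such that $\tau y_m-y_m$ is nonzero and has $p$-power order. But
$$\tau y_m-y_m=\chi(\sigma)(\tau x_m-x_m).$$
So $\tau x_m-x_m$ is torsion, and $\chi(\sigma)$ kills its $p$-primary part. Hence $\tau y_m-y_m$ has order prime to $p$, a contradiction. ∎

**Proposition 6.3.** *If an abelian variety $A$ has a generic small sequence in $A(K^{\rm ab};r)$, then $A$ has complex multiplication.*

*Proof.* We may assume that $A$ is geometrically simple, and that $A[3]$ and all endomorphisms are defined over $K$. Suppose $A$ does not have CM.

By Faltings' theorem [Fal], the image of $G_K$ in ${\rm GL}(T_3A)$ is non-abelian. By Chebotarev's theorem, there is a good place $v\mid p$ with $p>\max(r,3)$ whose Frobenius is not central in this image. The image is trivial modulo $3$, so taking logarithms shows that no positive power of this Frobenius is central. Apply Proposition 2.2 at $v$, with $F=K^{\rm ab}$.

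In case (U), Lemma 6.1 shows that a power of Frobenius acts as an element of ${\rm End}(A)\otimes\mathbb Q$. It is then central, a contradiction.

In case (R), the differences $\tau^ax_m-x_m$ give infinitely many $p$-power torsion points of degree at most $r^2$ over $K^{\rm ab}$. A compact $p$-adic Lie group has only finitely many open subgroups of given index. So all these points lie in $A(K'^{\rm ab})$ for one finite extension $K'/K$. This contradicts Zarhin's theorem [Za], by which a simple abelian variety without CM has finite torsion over the maximal abelian extension. ∎

## 7. Proofs of Theorems A and C

Let $P,A,T,\psi$ be as in Definition 1.2, and write $d$ for $d^l$. The map $\psi$ has a fixed point $o$ in the fibre $P_0$. Enlarge $K$ so that all these data are defined over $K$ and $T$ is split.

Then $P$ is the fibre product of the $\mathbb G_m$-torsors of line bundles $M_1,\dots,M_s$ on $A$, rigidified by $o$. The map $\psi$ is given by rigidified isomorphisms $M_i^{d}\cong\psi_A^*M_i$. The class of $M_i\otimes[-1]^*M_i^{-1}$ in ${\rm Pic}^0(A)$ is killed by the isogeny $\psi_A^*-d$, so it is torsion. Hence there is $e\ge1$ such that every $M_i^e$ and every $[e]^*M_i$ is symmetric.

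Rigidified line bundles on $A$ carry canonical metrics at all places. These are compatible with tensor products, with pullback by homomorphisms, and with rigidified isomorphisms [BG, §9.5]. For symmetric $M$ we therefore have isometries over $K(b)$:
$$M_{jb}\cong M_b^{\,j^2}\quad(j\in\mathbb Z),\qquad M_b^{\,2N}\cong M_0\quad\text{if }Nb=0. \tag{7.1}$$
Here $M_0$ is the trivialized fibre at the origin. The second isometry follows from the first with $j=N$ and $j=N+1$.

Call a point of $P(\bar K)$ *unitary* if it lies over a torsion point of $A$ and all its coordinates have norm $1$ at all places.

**Lemma 7.1.** *The unitary points over a torsion point $a$ form one $T_{\rm tors}$-orbit, and one of them is defined over $K(A_{\rm tors})$. Unitary points are preperiodic.*

*Proof.* For existence, replace $M_i$ by $M=[e]^*M_i$, and $a$ by an $e$-th division point. If $Na=0$, choose $b$ with $2Nb=a$. Then $2N^2b=0$, so (7.1) gives $M_a\cong M_b^{4N^2}\cong M_0$ over $K(b)$.

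By Kronecker's theorem, two unitary points in one fibre differ by a torsion point of $T$. The map $\psi$ preserves unitary points. The orbit of a unitary point lies in finitely many fibres and is defined over one number field, so it is finite. ∎

### Proof of Theorem C

Clearly (2) implies (1).

Assume (1). By Theorem B, $f$ is exceptional. A generic small sequence lifts to a generic sequence in $P$ of bounded degree over $K^{\rm ab}$, after enlarging $K$. The variety $P$ is open in the normalization of $X$ in $\bar K(P)$. There $\psi$ extends to a polarized map, with canonical height $\hat h\circ\pi$. By (1.1), the image of the sequence in $A$ is small, and it is generic. Proposition 6.3 gives (3).

Assume (3). After enlarging $K$, all torsion points of $A$ are defined over $K^{\rm ab}$. By Lemma 7.1, the unitary points are then abelian, preperiodic and Zariski dense. Their images under $\pi$ give (2). ∎

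### Proof of Theorem A

Suppose the theorem fails. Then the set of non-preperiodic points of $X(F;r)$ has a core of positive dimension. Replace $X$ by the normalization of a periodic component of maximal dimension, $f$ by an iterate, and $K$ by a finite extension. We obtain a generic small sequence of non-preperiodic points of $X(F;r)$.

By Theorem B, $f$ is exceptional. After enlarging $K$ and $r$, the sequence lifts to a small sequence of non-preperiodic points $z_m\in P(F;r)$. By (1.1), the sequence $\alpha(z_m)$ is small. By Proposition 6.2, $\alpha(z_m)$ is torsion for large $m$.

Write $z_m=t_mz_m'$ with $t_m\in T(\bar K)$ and $z'_m$ unitary. The difference morphism $P\times_AP\to T$ intertwines $\psi\times\psi$ with $[d]$. So (1.1) gives $h(t_m)\to0$.

We have no bound on the degree of $t_m$ over $F$, so we twist once more. By a theorem of Serre [Wi, Théorème 3], there is $c\ge1$ such that the image of $G_K$ in ${\rm Aut}(A_{\rm tors})$ contains all $c$-th powers of homotheties. Choose $\sigma\in G_K$ acting as $2^c$ on torsion of odd order and as $3^c$ on $2$-power torsion. Put
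$$\Theta(t)=(t-4^c)(t-9^c).$$

Fix $i$ and a large $m$. Let $M=M_i^e$, and let $a=\alpha(z_m)$ have order $N$. Let $y,y'\in M_a$ and $\lambda\in\bar K^\times$ be the $e$-th powers of the $i$-th coordinates of $z_m$, $z_m'$ and $t_m$. Thus $y=\lambda y'$.

Choose an integer $j$ congruent to $2^c$ modulo the odd part of $N$, and to $3^c$ modulo the $2$-part of $2N$. Then $\sigma a=ja$ and $2N\mid\Theta(j^2)$. By (7.1),
$$u_m=\sigma^2y\otimes(\sigma y)^{-(4^c+9^c)}\otimes y^{36^c}\ \in\ M_a^{\Theta(j^2)}\cong M_0 .$$
So $u_m$ is a nonzero element of $K(z_m,\sigma z_m,\sigma^2z_m)$. It has degree at most $r^3$ over $F$.

The same expression formed with $y'$ has absolute value $1$ at every place, so it is a root of unity. Hence $u_m$ equals $\lambda^{\Theta(\sigma)}$ up to a root of unity, and $h(u_m)\to0$.

By Proposition 6.2, $u_m$ is a root of unity for large $m$. No root of $\Theta$ is a root of unity, so $\Theta(\sigma)$ is injective on $\bar K^\times\otimes\mathbb Q$. Therefore $\lambda$ is a root of unity.

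This holds for every $i$, so $t_m$ is torsion. Then $z_m$ is unitary, hence preperiodic. This contradiction proves Theorem A. ∎
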